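\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\newtheorem*{thmD}{Theorem D}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\leb}{\mathcal{L}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\graph}{graph}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\re}{Re}

\title[Weierstrass-type functions: countably many exceptions]{Hausdorff dimension of Weierstrass-type functions: countably many exceptions}
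\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the functions
$$f_a(x)=\sum_{n=0}^\infty a^n g(b^nx),$$
where $b>1$ is real and $g$ is non-constant, Lipschitz and almost periodic. We prove that the graph of $f_a$ has Hausdorff dimension $D=2+\log a/\log b$ for all but countably many $a\in(1/b,1)$. The same holds with stationary random amplitudes and phases. Exceptions do occur: for a suitable real analytic $g$ there are infinitely many $a$ for which the box dimension is $D$ and the Hausdorff dimension is smaller. The method also applies to every self-similar process with stationary increments, continuous non-zero paths and integrable local supremum: all but countably many of its fractional integrals have graphs of the expected dimension.
\end{abstract}

\maketitle

\section{Introduction}

The Weierstrass function $\sum a^n\cos(2\pi b^nx)$ is nowhere differentiable for $1/b<a<1$ (Hardy \cite{Ha}). If the cosine is replaced by a bounded Lipschitz function $g$, one obtains a function
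\begin{equation}\label{fa}
f_a(x)=\sum_{n=0}^\infty a^n g(b^nx)
\end{equation}
which is H\"older continuous with exponent $-\log a/\log b$. Its graph therefore has dimension at most
$$D=2+\frac{\log a}{\log b},$$
and the basic problem is to decide when this bound is attained. For the box dimension the theory was developed for almost periodic $g$. Kaplan, Mallet-Paret and Yorke \cite{KMY} in 1984, and later Hu and Lau \cite{HL}, showed that the box dimension equals $D$ under suitable non-degeneracy assumptions.

The Hausdorff dimension is harder. After the lower bounds of Mauldin and Williams \cite{MW} and of Przytycki and Urba\'nski \cite{PU}, the value $D$ was obtained for randomized series. Hunt \cite{Hu} used independent uniform phases. Romanowska \cite{Ro} used independent uniform amplitudes, and also gave conditions under which the occupation measure has an $L^2$ density.

For the deterministic cosine series with integer $b$, the formula was proved by Bara\'nski, B\'ar\'any and Romanowska \cite{BBR} for a range of $a$, and by Shen \cite{Sh} for all $a$. Ren and Shen \cite{RS} showed that for integer $b$ and analytic periodic $g$ it fails only if $f_a$ is analytic, which happens for finitely many $a$. Li, Pan, Tong and Xu \cite{LPTX} extended this to periodic $g\in C^r$, $r>1$. Real bases were treated recently by Iuzhakov for the cosine (see \cite[Section 1]{Liu}) and by Liu \cite{Liu} for analytic periodic $g$.

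These proofs rely either on infinitely many independent random parameters or on the periodicity of $g$. We show that neither is needed if one discards countably many values of $a$. Throughout, graphs and occupation measures are taken over $[0,1]$, and almost periodicity is meant in the sense of Bohr.

\begin{thmA}
Let $f_a(x)=\sum_{n=0}^\infty a^n\xi_n\, g(b^nx+\theta_n)$, where
\begin{enumerate}
\item $b>1$ is a real number,
\item $g:\R\to\R$ is non-constant, Lipschitz and almost periodic,
\item $(\xi_n,\theta_n)_{n\in\Z}$ is a stationary ergodic sequence with values in $[-1,1]\times\R$, and $\Prob(\xi_0\ne0)>0$.
\end{enumerate}
Then there is a non-random countable set $E$ such that almost surely, for all $a\in(1/b,1)\setminus E$,
$$\dim_H\graph f_a=\dim_B\graph f_a=2+\frac{\log a}{\log b},$$
and the occupation measure of $f_a$ has Hausdorff dimension $1$.

Moreover, condition \textup{(2)} may be replaced by the assumption that $g$ is periodic, $\gamma$-H\"older and strictly monotone on some interval. The conclusion then holds for $a\in(b^{-\gamma},1)\setminus E$.
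\end{thmA}

\begin{remark}
Condition (3) allows $\xi_n=1$ and $\theta_n=0$, so the theorem covers the deterministic function \eqref{fa}.
\end{remark}

The proof uses only the scaling of the increments of $f_a$ and their analytic dependence on $a$. For this reason it also applies to functions with no lacunary structure. The change of $a$ is then replaced by Riemann--Liouville fractional integration,
$$I^\beta f(t)=\frac1{\Gamma(\beta)}\int_0^t(t-u)^{\beta-1}f(u)\,du .$$

\begin{thmB}
Let $0<H<1$ and let $(X(t))_{t\in\R}$ be a real process such that
\begin{enumerate}
\item $X$ has continuous paths, $X(0)=0$, and almost surely $X\not\equiv0$,
\item $X$ has stationary increments,
\item for some $b>1$ the process $b^HX(\cdot/b)$ has the same law as $X$,
\item $\E\sup_{[0,1]}|X|<\infty$.
\end{enumerate}
Then for all but countably many $\beta\in(0,1-H)$, almost surely
$$\dim_H\graph I^\beta X=2-H-\beta .$$
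\end{thmB}

No mixing is assumed, and no bound on the density of $X(1)$, which the usual energy method would require. In particular the theorem has deterministic consequences. Following K\^ono \cite{Ko}, call a continuous function $f:[0,1]\to\R$ \emph{self-affine} with exponent $H\in(0,1)$ if for some integer $b\ge2$ and signs $\epsilon_0,\dots,\epsilon_{b-1}$,
$$f\Big(\frac{i+t}b\Big)-f\Big(\frac ib\Big)=\epsilon_i\,b^{-H}f(t)\qquad(0\le i<b,\ 0\le t\le1).$$

\begin{corC}
If $f$ is a non-constant self-affine function with exponent $H$, then $\dim_H\graph I^\beta f=2-H-\beta$ for all but countably many $\beta\in(0,1-H)$.
\end{corC}

For $f$ itself the formula can fail. If $b=5$, $b^H=3$ and the signs are $+,+,-,+,+$, then the graph has dimension $\log_3(2+3^H)<2-H$, see \cite{Ur}. Our last result shows that the same drop occurs in the class of Kaplan, Mallet-Paret and Yorke. Thus the dichotomy of \cite{RS,Liu} does not extend to almost periodic $g$, and ``countable'' cannot be replaced by ``finite'' in Theorem A.

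\begin{thmD}
Let $b\ge2$ be an integer. Let $A\subset(1/b,1)$ be a non-empty set of simple zeros of a power series with real, absolutely summable coefficients. Then there is a real analytic, Lipschitz, almost periodic function $g$ such that the function \eqref{fa} satisfies
$$\dim_H\graph f_a<\dim_B\graph f_a=2+\frac{\log a}{\log b}\qquad\text{for every }a\in A.$$
\end{thmD}

One can take for $A$ any non-empty finite set. One can also take the infinite set $\{1-e^{-\pi l}:l\ge1\}$, which consists of simple zeros of $(1-z)^2\sin\log(1-z)$. The Taylor coefficients of this function are $O(j^{-3})$.

Here is the idea behind Theorems A and B. For a self-similar process with stationary increments, the normalized occupation measures over long intervals converge to a random measure on $\R$. The dimension can drop only if this limit is not Lebesgue measure. Outside a countable set, each parameter is approached by other parameters with almost the same limit. Two points at the same height for the first parameter are at slightly different heights for the second. Magnifying this difference, we find that the limit is translation invariant.

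Small exceptional sets are familiar in the theory of self-similar measures, from the work of Hochman \cite{Ho} and Varj\'u \cite{Va} to the recent proofs of the exact overlaps conjecture \cite{OA,KK}. The work closest to our method is that of Wu \cite{Wu}. He proved countability for transversal families of self-similar measures and for orthogonal projections of ergodic CP-distributions, also by comparing nearby parameters. His proof uses transversality and Hochman's inverse theorem, and ours uses neither. Obtaining invariance by magnifying a small displacement is an idea from measure rigidity, see \cite{BQ,EM}. Our method does not identify the exceptional parameters, and it does not give absolute continuity of the occupation measure.

Section 2 contains the notation, the statement of the main proposition and a geometric lemma. Theorem A is deduced from them in Section 3, and Theorem B and Corollary C in Section 4. The proposition is proved in Section 5. The example of Theorem D is constructed in Section 6.

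\section{Preliminaries}

We write $\leb$ for Lebesgue measure, and $\dim_H$, $\dim_B$ for the Hausdorff and box dimensions. For a measure $\mu$ we put $\dim_H\mu=\inf\{\dim_HY:\mu(Y)>0\}$. By the mass distribution principle, $\dim_H\mu\ge d$ if the lower local dimension of $\mu$ is at least $d$ almost everywhere, see \cite{Fa}. The occupation measure $\mu_f$ of a function $f$ is the image of $\leb|_{[0,1]}$ under $f$. We also put
$$M_f(\ell,r)=\leb\{t\in[-\ell,\ell]:|f(t)|\le r\}.$$

Let $J\subset(0,1)$ be an open interval. Denote by $\mathcal X$ the space of continuous functions $(z,t)\mapsto F_z(t)\in\C$ on $\{z\in\C:\re z\in J\}\times\R$ which are holomorphic in $z$, are real for real $z$, and vanish for $t=0$. With locally uniform convergence it is a Polish space. Translations and dilations act on $\mathcal X$ by
$$(\tau_uF)_z(t)=F_z(u+t)-F_z(u),\qquad(\sigma_cF)_z(t)=c^zF_z(t/c),$$
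and $\tau_u\sigma_c=\sigma_c\tau_{u/c}$.

\begin{defi}\label{family}
A random element $F$ of $\mathcal X$ is a \emph{scaling family} if
\begin{enumerate}
\item[(S1)] $\tau_uF$ has the same law as $F$ for every $u\in\R$,
\item[(S2)] $\sigma_bF$ has the same law as $F$ for some $b>1$,
\item[(S3)] almost surely, there is no $t\ne0$ such that $F_z(t)=0$ for all $z$,
\item[(S4)] $\E\sup_{[0,1]}|F_s|<\infty$ for every $s\in J$.
\end{enumerate}
\end{defi}

The following proposition is the core of the paper. It is proved in Section \ref{secmain}.

\begin{prop}\label{main}
Let $F$ be a scaling family. For all but countably many $s\in J$, the function $h=F_s$ almost surely satisfies
\begin{align}
\liminf_{r\to0}\frac{\log M_h(\ell,r)}{\log r}&\ge1\qquad\text{for every }\ell>0,\label{strip}\\
\liminf_{r\to0}\frac{\log M_h(r,r)}{\log r}&\ge2-s.\label{square}
\end{align}
\end{prop}

To pass from a random function to a given one we use a version of the local entropy averages of Hochman and Shmerkin \cite{HS}. For series with periodic $g$ the same argument appears in \cite[Theorem 3.1]{Liu}.

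\begin{lemma}\label{transfer}
Let $b>1$, $0<s<1$, and let $f:\R\to\R$ satisfy $|f(x)-f(y)|\le L|x-y|^s$. Define $f_{x,n}\in C[-1,1]$ by
$$f_{x,n}(t)=b^{ns}\big(f(x+b^{-n}t)-f(x)\big).$$
Suppose that for almost every $x\in[0,1]$ the measures $\frac1N\sum_{n<N}\delta_{f_{x,n}}$ converge weakly to a probability measure $Q$, and that $Q$-almost every $h$ satisfies \eqref{strip} with $\ell=1$. Then $\dim_H\mu_f=1$ and $\dim_H\graph f\ge2-s$.
\end{lemma}

\begin{proof}
Fix $\eps\in(0,1)$. The function $h\mapsto M_h(1,r)$ is upper semicontinuous, so the set
$$G=\big\{h:\ 2M_h\big(1,(L+2)b^{-ms}\big)<b^{-ms(1-\eps)}\big\}$$
is open. By \eqref{strip} we can fix an integer $m\ge1$ with $Q(G)>1-\eps$. Call $n$ \emph{good} for $x$ if $f_{x,n}\in G$. Let $\D_n$ be the partition of $[0,1)$ into dyadic intervals with length in $(b^{-n}/2,b^{-n}]$.

Let $P\in\D_N$ and let $N'\ge N$ be real. Suppose that $Y\subset P$ is a Borel set, that $f(Y)$ has diameter at most $2b^{-N's}$, and that every $x\in Y$ has at least $k$ good integers in $[N,N'-m]$. We claim that
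\begin{equation}\label{count}
\leb(Y)\le m\,\leb(P)\,b^{-s(1-\eps)k}.
\end{equation}
For $x\in Y$ and $N\le n\le N'-m$, let $p_n(x)$ be the proportion of the interval $\D_n(x)$ covered by those intervals of $\D_{n+m}$ which meet $Y$. Every point $y$ so covered satisfies $|y-x|\le b^{-n}$ and $|f(y)-f(x)|\le(L+2)b^{-(n+m)s}$. Hence $p_n(x)\le b^{-ms(1-\eps)}$ if $n$ is good for $x$, and $0<p_n(x)\le1$ always.

Let $n_1<\dots<n_q$ be the integers of $[N,N'-m]$ in one residue class modulo $m$. Descending induction on $i$ gives
$$\int_{Y\cap P'}\prod_{j=i}^qp_{n_j}(x)^{-1}\,dx\le\leb(P')\qquad\text{for }P'\in\D_{n_i}.$$
So the points of $Y$ with at least $k/m$ good integers in this class have measure at most $\leb(P)b^{-s(1-\eps)k}$. Summing over the $m$ classes proves \eqref{count}.

For almost every $x$, the averages of $\delta_{f_{x,n}}$ over $n\in[0,N-m]$ and over $n\in[N,N/s-m]$ both tend to $Q$. Let $Y_{N_0}$ be the set of $x$ such that for all $N\ge N_0$ these two ranges contain at least $(1-\eps)N$ and $(1-\eps)(N/s-N)$ good integers, respectively. Since $G$ is open, the sets $Y_{N_0}$ increase to a set of full measure. By \eqref{count}, for $r=b^{-N}$ with $N\ge N_0$ and any $u,v\in\R$,
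\begin{align*}
\leb\{x\in Y_{N_0}:|f(x)-v|\le r^s\}&\le Cr^{s(1-\eps)^2},\\
\leb\{x\in Y_{N_0}:|x-u|\le r,\ |f(x)-v|\le r\}&\le Cr^{1+(1-s)(1-\eps)^2}.
\end{align*}
Apply the mass distribution principle, and let $N_0\to\infty$ and $\eps\to0$.
\end{proof}

\section{Hausdorff dimension}

In this section we prove Theorem A. Both of its cases are treated together, with $\gamma=1$ if $g$ is Lipschitz. Put $J=(0,\gamma)$ and $a=b^{-s}$ with $s\in J$, so that $D=2-s$.

\subsection{Upper bound}
We have
$$|f_a(x)-f_a(y)|\le C\sum_{n=0}^\infty b^{-ns}\min\{1,(b^n|x-y|)^\gamma\}\le L|x-y|^s.$$
Thus the graph is covered by $O(r^{s-2})$ squares of side $r$, and its upper box dimension is at most $2-s$.

\subsection{Lower bound}
We construct a scaling family which describes $f_a$ near a typical point.

Let $\Lambda\subset\R$ be the countable group generated by the numbers $b^i\lambda$, where $i\in\Z$ and $\lambda$ is a frequency of $g$. Let $K$ be the compact dual of the discrete group $\Lambda$, written additively. The homomorphism $\iota:\R\to K$ given by $\iota(x)(\lambda)=e^{2\pi i\lambda x}$ has dense image. By Bohr's approximation theorem, $g=G\circ\iota$ for a continuous function $G$ on $K$. Multiplication by $b$ on $\Lambda$ induces an automorphism $B$ of $K$ with $B\iota(x)=\iota(bx)$. It is mixing for Haar measure, because no non-zero element of $\Lambda$ has a finite orbit.

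Take a Haar distributed $\zeta\in K$, independent of $(\xi_n,\theta_n)_{n\in\Z}$, and put $\kappa_i=\iota(\theta_i)+B^i\zeta$. The sequence $(\xi_i,\kappa_i)_{i\in\Z}$ is stationary and ergodic. Define
\begin{equation}\label{bilateral}
F_z(t)=\sum_{i\in\Z}b^{-iz}\xi_i\big(G(\kappa_i+\iota(b^it))-G(\kappa_i)\big).
\end{equation}

\begin{lemma}
$F$ is a scaling family.
\end{lemma}

\begin{proof}
Each function $g_\kappa(t)=G(\kappa+\iota(t))$ is a uniform limit of translates of $g$. Hence the terms of \eqref{bilateral} are $O(b^{-i\re z}\min\{1,|b^it|^\gamma\})$. It follows that $F\in\mathcal X$ and that (S4) holds. The map $\tau_u$ replaces $\zeta$ by $\zeta+\iota(u)$, and $\sigma_b$ shifts the sequence $(\xi_i,\kappa_i)$. This gives (S1) and (S2).

To prove (S3), let $K_0$ be the set of $\kappa$ such that $g_\kappa(t)\ne g_\kappa(0)$ for all sufficiently small $t\ne0$. In the first case of the theorem $g_\kappa$ is Lipschitz and non-constant, so it has a non-zero derivative on a set of positive measure. In the second case it is strictly monotone on an interval. In both cases $\leb\{u:\kappa+\iota(u)\in K_0\}>0$ for every $\kappa$. By Fubini's theorem $K_0$ has positive Haar measure. By ergodicity, there is almost surely an index $i$ with $\xi_i\ne0$ and $\kappa_i\in K_0$.

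For fixed $t$, \eqref{bilateral} is a Laurent series in $b^{-z}$, so it vanishes identically only if all of its terms do. Therefore the variable
$$\delta(F)=\inf\{|t|:\ t\ne0,\ F_z(t)=0\text{ for all }z\}\in[0,\infty]$$
is almost surely positive. It has the same law as $\delta(\sigma_bF)=b\,\delta(F)$. Hence it is almost surely infinite, which is (S3).
\end{proof}

It remains to check the convergence required in Lemma \ref{transfer}. Let $S$ be the shift on the compact space $W=([-1,1]\times K)^\Z$. Almost surely the point $w=(\xi_i,\iota(\theta_i))_{i\in\Z}$ is generic for its law $\pi$ under $S$. Fix such a realization. For $\Phi\in C(W)$ and $\lambda\in\Lambda\setminus\{0\}$, expanding the square gives
$$\int_0^1\Big|\frac1N\sum_{n<N}\Phi(S^nw)e^{2\pi i\lambda b^nx}\Big|^2dx=O(1/N).$$
So for almost every $x$ these averages tend to zero along the squares $N=k^2$, and then along all $N$ because the terms are bounded. Consequently, for almost every $x$ the sequence $(S^nw,\iota(b^nx))$ is equidistributed in $W\times K$ with respect to the product of $\pi$ and Haar measure.

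For each $s\in J$, formula \eqref{bilateral} defines a continuous map $(w,\zeta)\mapsto F_s$ from $W\times K$ to $C[-1,1]$. The function $(f_a)_{x,n}$ is the value of this map at $(S^nw,\iota(b^nx))$ with the terms $i<-n$ omitted. The omitted part is $O(b^{-n(\gamma-s)})$. Hence $\frac1N\sum_{n<N}\delta_{(f_a)_{x,n}}$ converges to the law of $F_s$.

If $s$ lies outside the countable set of Proposition \ref{main}, then Lemma \ref{transfer} gives $\dim_H\mu_{f_a}=1$ and $\dim_H\graph f_a\ge2-s$. This proves Theorem A.\qed

\section{Proof of Theorem B}

By assumptions (2)--(4), $\E\sup_{[-R,R]}|X|\le CR^H$ for $R\ge1$. So almost surely $|X(u)|=O(|u|^{H+\eps})$ as $|u|\to\infty$, for every $\eps>0$. Put $J=(H,1)$, and for $\beta=z-H$ define
\begin{equation}\label{frac}
F_z(t)=\frac1{\Gamma(\beta)}\int_\R\big((t-u)_+^{\beta-1}-(-u)_+^{\beta-1}\big)X(u)\,du .
\end{equation}

\begin{lemma}
$F$ is a scaling family.
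\end{lemma}

\begin{proof}
The kernel is locally integrable, and it is $O(|u|^{\re\beta-2})$ as $u\to-\infty$. Since $\re\beta+H<1$, we get $F\in\mathcal X$ and (S4). The kernel has integral zero, so replacing $X$ by $X(u+\cdot)-X(u)$ replaces $F$ by $\tau_uF$. Replacing $X$ by $b^HX(\cdot/b)$ replaces $F$ by $\sigma_bF$. This gives (S1) and (S2).

Suppose that $t\neq0$ and $F_z(t)=0$ for all $z$. The function
$$Y(u)=\int_0^u\big(X(t-v)-X(-v)\big)dv=\int_0^tX(v)\,dv-\int_{-u}^{t-u}X(v)\,dv$$
is $O(u)$ as $u\to0$ and $O(u^{H+\eps})$ as $u\to\infty$. Integration by parts gives
$$\Gamma(\beta)F_z(t)=\lim_{R\to\infty}\int_0^Ru^{\beta-1}Y'(u)\,du=(1-\beta)\int_0^\infty u^{\beta-2}Y(u)\,du,$$
and the last integral converges absolutely. By uniqueness of the Mellin transform, $Y=0$ on $(0,\infty)$. Thus $X(t-u)=X(-u)$ for all $u>0$, and $X$ is bounded on $(-\infty,0]$.

It remains to see that this event is null. The variable $\sup_{u\le0}|X(u)|$ has the same law as $b^H$ times itself, so it is almost surely $0$ or $\infty$. The events $\{X\text{ is constant on }(-\infty,R]\}$ decrease with $R$ and all have the same probability, which is therefore $\Prob(X\equiv0)=0$. This proves (S3).
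\end{proof}

\begin{proof}[Proof of Theorem B]
Let $s=H+\beta$ lie outside the countable set of Proposition \ref{main}. By (S1) and Fubini's theorem, almost surely \eqref{square} holds for $h=(\tau_xF)_s$ for almost every $x$. This says that the lift of $\leb$ to the graph of $F_s$ has lower local dimension at least $2-s$ almost everywhere.

On the other hand, the expected oscillation of $F_s$ on an interval of length $b^{-n}$ is $O(b^{-ns})$. So the expected number of squares of side $b^{-n}$ needed to cover the graph over a bounded interval is $O(b^{n(2-s)})$. By the Borel--Cantelli lemma, the upper box dimension of this graph is almost surely at most $2-s$. We conclude that almost surely
\begin{equation}\label{every}
\text{the graph of $F_s$ over every interval has Hausdorff dimension $2-s$.}
\end{equation}
For $t>0$ the difference $F_s(t)-I^\beta X(t)$ is the part of \eqref{frac} with $u<0$, and this is a $C^1$ function on $(0,\infty)$. Adding such a function is a locally bi-Lipschitz map of $(0,\infty)\times\R$. It preserves the Hausdorff dimension of the graph, and the theorem follows.
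\end{proof}

\begin{proof}[Proof of Corollary C]
The function $f$ is $H$-H\"older. Extend it to $\R$ by constants. Let $x$ be uniform on $[0,1]$, and put $X_n(t)=b^{nH}(f(x+b^{-n}t)-f(x))$. The laws of the $X_n$ are carried by a compact subset of $C(\R)$. Let the law of $X$ be a weak limit point of their Ces\`aro averages.

Since $X_{n+1}=b^HX_n(\cdot/b)$, the process $X$ satisfies assumption (3) of Theorem B. It has stationary increments, because a shift by $b^{-n}u$ changes the law of $x$ by $O(b^{-n})$ in total variation. Each $X_n$ belongs to the closed set of functions $h$ for which there are $u\in[-1,0]$ and a sign such that
$$h(u+t)-h(u)=\pm f(t)\qquad(0\le t\le1).$$
Hence so does $X$. In particular $X\not\equiv0$, and all the assumptions of Theorem B hold. For such a point $u$, the function $F_{H+\beta}(u+t)\mp I^\beta f(t)$ is $C^1$ on $(0,1]$. The corollary now follows from \eqref{every}.
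\end{proof}

\section{Proof of Proposition \ref{main}}\label{secmain}

Properties \eqref{strip} and \eqref{square} are not affected by the dilations $\sigma_c$. We may therefore replace $F$ by $\sigma_cF$, where $\log_bc$ is uniform on $[0,1]$ and independent of $F$. This is again a scaling family, and its law is invariant under all dilations, in particular under $\sigma_2$.

We add a random dyadic grid. Let $e=(e_i)_{i\in\Z}$ be independent fair digits in $\{0,1\}$, independent of $F$. Let $\Prob$ be the law of $\omega=(F,e)$ on $\Omega=\mathcal X\times\{0,1\}^\Z$. The invertible map $T(F,e)=(\sigma_2F,(e_{i+1})_{i\in\Z})$ preserves $\Prob$. For $n\in\Z$ put
$$u_n=-\sum_{i>n}e_i2^{-i},\qquad I_n=[u_n,u_n+2^{-n}].$$
These intervals are nested and contain $0$, and $I_n(T\omega)=2I_{n+1}(\omega)$.

Let $\F_n$ be the $\sigma$-algebra generated by $\tau_{u_n}F$ and $(e_i)_{i\le n}$. Since $u_{n+1}=u_n+e_{n+1}2^{-n-1}$, we have
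$$\F_{n+1}=\F_n\vee\sigma(e_{n+1})=T^{-1}\F_n,$$
and the $\F_n$ together generate the Borel $\sigma$-algebra of $\Omega$. By (S1), $\tau_{u_n}F$ is independent of $e$. So the digits $e_i$ with $i>n$ are independent of $\F_n$, and given $\F_n$ the variable $-u_n$ is uniform on $[0,2^{-n}]$.

For $s\in J$ and $n\ge0$, let $\nu_n^s=\nu_n^s(\omega)$ be the image of normalized Lebesgue measure on the long interval $I_{-n}$ under $F_s$. Directly from the definitions,
\begin{equation}\label{zoom}
\nu_n^s(T^k\omega)\text{ is the law of }2^{ks}F_s(t)\text{ for $t$ uniform on }I_{k-n}.
\end{equation}
We study these measures through the functions
$$\rho_n^s(\omega,y)=-\frac{d}{dy}\log(\nu_n^s*\varphi)(y),$$
where $\varphi$ is the standard Gaussian density. We regard them as random variables on $\Omega\times\R$ with the measure $\Prob\otimes\varphi\,dy$. We write $\|\cdot\|$ for the corresponding $L^2$ norm and $Z$ for the second coordinate.

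\begin{lemma}\label{martingale}
For each $s$, the sequence $(\rho_n^s)_{n\ge0}$ is a reverse martingale. It converges almost everywhere and in $L^2$ to a limit $\rho^s$. For each $n$, the map $s\mapsto\rho_n^s$ is continuous in $L^2$.
\end{lemma}

\begin{proof}
Put $U_n=-F_s(u_{-n})=(\tau_{u_{-n}}F)_s(-u_{-n})$. The conditional law $m_n$ of $U_n$ given $\F_{-n}$ is the translate of $\nu^s_n$ by $U_n$. Let $\mathcal G_n=\F_{-n}\vee\sigma(U_n+Z)$. By Bayes' formula, with $y=U_n+Z$,
$$\E(Z\mid\mathcal G_n)=\frac{\int(y-v)\varphi(y-v)\,dm_n(v)}{\int\varphi(y-v)\,dm_n(v)}=\rho_n^s(\omega,Z).$$
The difference $U_{n+1}-U_n=-(\tau_{u_{-n}}F)_s(-2^ne_{-n})$ is $\F_{-n}$-measurable. Hence $\mathcal G_{n+1}\subset\mathcal G_n$, and the reverse martingale theorem applies. Finally, $\rho_n^s(\omega,y)$ is continuous in $s$ for fixed $\omega$ and $y$, and $\E|\rho_n^s|^4\le\E Z^4$. This gives continuity in $L^2$.
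\end{proof}

We can now define the exceptional set. Put $v(s)=\|\rho^s\|^2$ and
$$E=\{s\in J:\ (s,v(s))\text{ is an isolated point of the graph of }v\}.$$
A subset of the plane has at most countably many isolated points, so $E$ is countable. \emph{From now on we fix $s\in J\setminus E$}, together with a sequence $s_j\to s$ such that $s_j\ne s$ and $v(s_j)\to v(s)$.

\begin{lemma}\label{stable}
If $n_j\to\infty$, then $\|\rho^{s_j}_{n_j}-\rho^s\|\to0$.
\end{lemma}

\begin{proof}
Fix $m$. Martingale increments are orthogonal, so for $n_j\ge m$,
$$\|\rho^{s_j}_{n_j}-\rho^{s_j}_m\|^2=\|\rho^{s_j}_m\|^2-\|\rho^{s_j}_{n_j}\|^2\le\|\rho^{s_j}_m\|^2-v(s_j).$$
The right side tends to $\|\rho^s_m\|^2-v(s)=\|\rho^s_m-\rho^s\|^2$. Since also $\rho_m^{s_j}\to\rho_m^s$, we get
$$\limsup_{j\to\infty}\|\rho^{s_j}_{n_j}-\rho^s\|\le2\|\rho^s_m-\rho^s\|.$$
Now let $m\to\infty$.
\end{proof}

Let $\Omega_s$ be the set of $\omega$ for which $\rho^s(\omega,\cdot)$ is not almost everywhere constant.

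\begin{lemma}\label{limit}
The set $\Omega_s$ is $T$-invariant up to a null set. For almost every $\omega\notin\Omega_s$ there are constants $c_n>0$ such that $\nu_n^s/c_n$ converges vaguely to $\leb$.
\end{lemma}

\begin{proof}
By Doob's inequality $\sup_n|\rho_n^s|\in L^2$. By dominated convergence, for almost every $\omega$ we have $\rho_n^s(\omega,\cdot)\to\rho^s(\omega,\cdot)$ in $L^1_{\rm loc}(\R)$. Put $c_n=\int\varphi\,d\nu_n^s$. The probability measures $\pi_n=\varphi\,\nu_n^s/c_n$ satisfy
$$\int e^{yv}\,d\pi_n(v)=e^{y^2/2}\,\frac{(\nu_n^s*\varphi)(y)}{c_n}=\exp\Big(\frac{y^2}2-\int_0^y\rho^s_n(\omega,v)\,dv\Big),$$
and this converges for every real $y$. By the continuity theorem for moment generating functions, $\pi_n$ converges weakly to a probability measure $\pi$ whose generating function is the limit. Hence $\nu_n^s/c_n$ converges vaguely to the non-zero measure $\nu(\omega)=\pi/\varphi$. Moreover, $\rho^s(\omega,\cdot)$ equals a constant $q$ if and only if $\pi$ is Gaussian with mean $-q$ and variance $1$. This holds if and only if $\nu(\omega)$ is proportional to $e^{-qv}\,dv$.

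By \eqref{zoom}, $\nu^s_{n+1}(T\omega)$ is the image of $\nu_n^s(\omega)$ under $v\mapsto2^sv$. So $\nu(T\omega)$ is proportional to the image of $\nu(\omega)$ under the same map. It follows that $\Omega_s$ is invariant, and that $q(T\omega)=2^{-s}q(\omega)$ on its complement. Since $T$ preserves $\Prob$, this forces $q=0$ almost everywhere on the complement.
\end{proof}

We will show that $\Omega_s$ is a null set. To do so we consider two points of the graph at the same height. Put $U=-F_s(u_0)$. Let $(\Prob_\omega)$ be the disintegration of $\Prob$ over $\F_0\vee\sigma(U)$, and let
$$\Prob_2=\int\Prob_\omega\otimes\Prob_\omega\,d\Prob(\omega).$$
Both marginals of $\Prob_2$ equal $\Prob$. A typical pair $\omega=(F,e)$, $\omega'=(F',e')$ satisfies $\tau_{u_0}F=\tau_{u_0'}F'$ and $U(\omega)=U(\omega')$. With $w=u_0-u_0'$ this means that
$$F'=\tau_wF,\qquad I_0(\omega')=I_0(\omega)-w,\qquad F_s(w)=0.$$
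By \eqref{zoom}, for every $s'\in J$ and $n\ge0$,
\begin{equation}\label{shift}
\rho_n^{s'}(T^n\omega',y)=\rho_n^{s'}\big(T^n\omega,\ y+2^{ns'}F_{s'}(w)\big).
\end{equation}

\begin{lemma}\label{drift}
$\Prob_2(\omega\in\Omega_s,\ w\ne0)=0$.
\end{lemma}

\begin{proof}
Suppose not. By (S3), if $w\ne0$ then $z\mapsto F_z(w)$ has a zero of finite order at $s$. So there are $k\ge1$, $C\ge1$ and a set $\mathcal E$ of pairs with $p=\Prob_2(\mathcal E)>0$, on which $\omega\in\Omega_s$ and
$$\frac1C\le\lim_{z\to s}\frac{|F_z(w)|}{|z-s|^k}\le C.$$
Fix $0<\eps<1/(3C)$. Let $n_j$ be the least integer with $2^{n_js_j}|s_j-s|^k\ge\eps$. Then $n_j\to\infty$. Note that $n_j$ does not depend on the pair. Put $t_j=2^{n_js_j}F_{s_j}(w)$. For each pair in $\mathcal E$ and all large $j$, the number $t_j$ belongs to the compact set
$$K_\eps=\{t:\ \eps/(2C)\le|t|\le3C\eps\}.$$

We metrize $L^1_{\rm loc}(\R)$ by $d(h_1,h_2)=\sum_{l\ge1}2^{-l}\min\{1,\int_{-l}^l|h_1-h_2|\}$. Translations by $|t|\le1$ are $2$-Lipschitz for $d$. Write $\approx$ between two sequences of random functions if their distance tends to zero in probability on $\mathcal E$. The points $\omega_j=T^{n_j}\omega$ and $\omega_j'=T^{n_j}\omega'$ both have law $\Prob$ under $\Prob_2$. We use Lemmas \ref{martingale} and \ref{stable}, and \eqref{shift} with $s'=s_j$ and with $s'=s$, to obtain
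\begin{align*}
\rho^s(\omega_j,\cdot+t_j)&\approx\rho^{s_j}_{n_j}(\omega_j,\cdot+t_j)=\rho^{s_j}_{n_j}(\omega'_j,\cdot)\\
&\approx\rho^s_{n_j}(\omega'_j,\cdot)=\rho^s_{n_j}(\omega_j,\cdot)\approx\rho^s(\omega_j,\cdot).
\end{align*}
Put
$$\Psi_\eps(\omega)=\min_{t\in K_\eps}d\big(\rho^s(\omega,\cdot+t),\rho^s(\omega,\cdot)\big).$$
We have shown that $\Psi_\eps(\omega_j)\to0$ in probability on $\mathcal E$. Also $\omega_j\in\Omega_s$ on $\mathcal E$, by invariance. Since $\omega_j$ has law $\Prob$, it follows that $\Prob(\Omega_s\cap\{\Psi_\eps\le\delta\})\ge p$ for every $\delta>0$. Therefore
$$\Prob(\Omega_s\cap\{\Psi_\eps=0\})\ge p.$$

The bound $p$ does not depend on $\eps$. Let $\eps\to0$ along a sequence and take the upper limit of these events. On a subset of $\Omega_s$ of measure at least $p$, the function $\rho^s(\omega,\cdot)$ then has arbitrarily small non-zero periods. Such a function is almost everywhere constant, which contradicts the definition of $\Omega_s$.
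\end{proof}

Lemma \ref{drift} says that on $\Omega_s$ the height of a point determines its position. A count of entropy shows that this is impossible for $s<1$.

\begin{lemma}\label{null}
$\Prob(\Omega_s)=0$.
\end{lemma}

\begin{proof}
Suppose not, and let $\Ent$ denote Shannon entropy in bits for the $T$-invariant measure $\Prob(\,\cdot\mid\Omega_s)$. By invariance, the $L^2$ distance between $\mathbf 1_{\Omega_s}$ and $\E(\mathbf 1_{\Omega_s}\mid\F_n)$ does not depend on $n$. It tends to zero as $n\to\infty$, so $\Omega_s\in\F_0$ up to a null set. Hence
$$\Ent(e_1,\dots,e_n\mid\F_0)=n.$$

Almost surely $u_0$ determines $e_1$, so Lemma \ref{drift} gives $\Ent(e_1\mid\F_0,U)=0$. Let $\eta(r)$ be the supremum of $\Ent(e_1\mid\F_0,Y)$ over all random variables $Y$ with $|Y-U|\le r$. We claim that $\eta(r)\to0$ as $r\to0$. Given $\eps>0$, choose a finite partition $\D$ of $\R$ into intervals, whose endpoints are not atoms of $U$, such that $\Ent(e_1\mid\F_0,\D(U))<\eps$. Then
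$$\Ent(e_1\mid\F_0,Y)\le\eps+\Ent(\D(U)\mid\D(Y)).$$
The probability that $\D(U)\ne\D(Y)$ tends to zero with $r$, uniformly in $Y$. The claim follows from Fano's inequality.

Let $V_n=\lfloor2^{ns}U\rfloor$. By (S4) the variable $U$ is integrable, so $\Ent(V_n)\le ns+O(1)$. For $0\le i<n$ the difference
$$U-2^{-is}\,U\circ T^i=F_s(u_i)-F_s(u_0)$$
is $\F_i$-measurable. So $\F_i$ and $V_n$ determine $U\circ T^i$ up to an error $2^{-(n-i)s}$. By invariance, $\Ent(e_{i+1}\mid\F_i,V_n)\le\eta(2^{-(n-i)s})$. The chain rule now gives
$$n\le\Ent(V_n)+\sum_{i=0}^{n-1}\Ent(e_{i+1}\mid\F_i,V_n)\le ns+o(n).$$
This is false for large $n$, since $s<1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{main}]
By Lemmas \ref{limit} and \ref{null}, almost surely
$$R_l=\frac{\nu_l^s([-2^{-s},2^{-s}])}{\nu_l^s([-1,1])}\longrightarrow2^{-s}\qquad\text{as }l\to\infty.$$
Fix $\eps\in(0,1)$ and let $G_L=\{R_l\le2^{-s(1-\eps)}\text{ for all }l\ge L\}$. These sets increase to a set of full measure. By Birkhoff's theorem, for almost every $\omega$ there is an $L$ such that the set $\{i\ge0:T^i\omega\in G_L\}$ has a density, and this density exceeds $1-\eps$.

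For integers $n\ge N$ put $m(N,n)=\leb\{t\in I_N:|F_s(t)|\le2^{-ns}\}$. By \eqref{zoom}, $m(N,n+1)/m(N,n)=R_{n-N}(T^n\omega)\le1$. Therefore
\begin{equation}\label{product}
-\log_2m(N,n)\ge N+s(1-\eps)\,\#\{i:N+L\le i<n,\ T^i\omega\in G_L\}.
\end{equation}
Almost surely $\bigcup_NI_N=\R$. Fix $N$ with $[-\ell,\ell]\subset I_N$ and let $n\to\infty$ in \eqref{product}. This shows that the lower limit in \eqref{strip} is at least $(1-\eps)^2$.

For \eqref{square}, take $N=\lfloor(1-\eps)\log_2(1/r)\rfloor$ and $n=\lfloor s^{-1}\log_2(1/r)\rfloor$. By the Borel--Cantelli lemma, almost surely $[-r,r]\subset I_N$ for all small $r$, and then $M_{F_s}(r,r)\le m(N,n)$. The ratio $n/N$ tends to a constant greater than $1$. So for small $r$ the cardinality in \eqref{product} is at least $(1-\eps)(n-N)$. Thus the lower limit in \eqref{square} is at least $1-\eps+(1-\eps)^2(1-s)$. Letting $\eps\to0$ completes the proof.
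\end{proof}

\section{Example -- exceptional parameters}

In this section we prove Theorem D. Fix an integer $b\ge2$ and write $W_ag(x)=\sum_{n\ge0}a^ng(b^nx)$. We first obtain a drop of dimension from a periodic function which is only H\"older. We then trade its periodicity for smoothness.

\begin{lemma}\label{stairs}
Let $a=b^{-s}$ with $0<s<1$. There are $\beta\in(s,1)$ and a $1$-periodic $\beta$-H\"older function $\psi$ such that for every $\beta$-H\"older function $h$,
$$\dim_H\graph(W_a\psi+h)<\dim_B\graph(W_a\psi+h)=2-s.$$
\end{lemma}

\begin{proof}
Choose $l$ so that $\beta=\log(b^l-1)/\log b^l>s$, and fix $0<\eps<s(\beta-s)$. We write numbers in base $b$, and call a block of $l$ digits equal to $b-1$ a \emph{stop block}. Let $\Theta$ be the distribution function of a random number in $[0,1]$ whose consecutive blocks of $l$ digits are independent and uniform among the other $b^l-1$ blocks. Then $\Theta$ is $\beta$-H\"older. For a large multiple $k$ of $l$, put
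$$\psi(x)=\sin\big(2\pi\Theta(b^kx)\big)\qquad(0\le x\le1),$$
and extend $\psi$ periodically. This function vanishes unless the first $k$ digits of $x$ are zero. It is constant on every $b$-adic interval of generation $il$, $i\geq1$, whose last $l$ digits form a stop block.

\emph{Box dimension.} As in Section 3.1, $W_a\psi$ is $s$-H\"older. It is not constant, since $\psi(x)=W_a\psi(x)-aW_a\psi(bx)$. Consider a $b$-adic interval of generation $n$ whose last $2l$ digits equal $b-1$. All the functions $\psi(b^jx)$ with $j<n$ are constant on it. So the oscillation of $W_a\psi$ there is $a^n$ times its oscillation on $[0,1]$. Hence the oscillation of $W_a\psi$ on every interval $I\subset[0,1]$ is comparable to $|I|^s$. Since $\beta>s$, the same holds for $W_a\psi+h$ on short intervals. Thus the box dimension is $2-s$.

\emph{Hausdorff dimension.} Consider a word $x_1\dots x_n$. Call $j\in[0,n-k]$ \emph{marked} if none of the $k/l$ consecutive blocks making up $x_{j+1}\dots x_{j+k}$ is a stop block. Form the \emph{reduced word} by keeping the digits $x_{j+1},\dots,x_{j+k}$ for all marked $j$ and replacing every other digit by $*$. We claim that if the first $n$ digits of $x$ and of $y$ give the same reduced word, then
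\begin{equation}\label{same}
|\psi(b^jx)-\psi(b^jy)|\le Cb^{-\beta(n-j)}\qquad(0\le j\le n).
\end{equation}
This is trivial for $j>n-k$. The two words have the same marked positions, and for unmarked $j\le n-k$ both values are zero. If $j$ is marked, let $j,j+l,\dots,j+il$ be the longest run of marked positions starting at $j$. The digits of $x$ and $y$ agree in the places $j+1,\dots,j+il+k$. If $j+il+k>n-l$, then \eqref{same} follows from the H\"older condition. Otherwise the next block is a stop block in both words, and the two values are equal. This proves \eqref{same}. Summing over $j$ and using $\beta>s$, we get
\begin{equation}\label{close}
|W_a\psi(x)-W_a\psi(y)|\le Ca^n.
\end{equation}

For Lebesgue measure, a given position is marked with probability $p=(1-b^{-l})^{k/l}$. Call a $b$-adic interval of generation $n$ \emph{typical} if its word has at most $2pn$ marked positions. Typical intervals give at most $\sum_{i\le2kpn}\binom nib^i$ reduced words. Since $kp\to0$ as $k\to\infty$, we can fix $k$ so that this number is at most $b^{\eps n}$.

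Put $r=a^n$. By \eqref{close}, the values of $W_a\psi$ on the typical intervals are covered by $b^{\eps n}=r^{-\eps/s}$ intervals of length $O(r)$. On an interval of length $r$ the function $h$ varies by $O(r^\beta)$. So the graph of $W_a\psi+h$ over the typical intervals is covered by $O(r^{-(2-\beta+\eps/s)})$ squares of side $r$.

Positions in one residue class modulo $k$ are marked independently. By Hoeffding's inequality, there are $O(b^{n(1-\delta)})$ intervals which are not typical, for some $\delta>0$. The graph over them is covered by $O(b^{n(2-s-\delta)})$ squares of side $b^{-n}$. For each $n$ the two families of squares cover the whole graph. Therefore
$$\dim_H\graph(W_a\psi+h)\le\max\{2-\beta+\eps/s,\ 2-s-\delta\}<2-s.$$
This proves the lemma.
\end{proof}

\begin{remark}
The same $\psi$ works for all parameters close to $a$. So the monotonicity assumption in the second part of Theorem A cannot simply be omitted.
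\end{remark}

\begin{proof}[Proof of Theorem D]
Let $\mathcal B$ be the uniform closure of the real trigonometric polynomials $\sum_\lambda c_\lambda e^{2\pi i\lambda x}$ with frequencies $\lambda\in[-1,1]$. By Bernstein's inequality, every $g\in\mathcal B$ satisfies $\|g^{(m)}\|_\infty\le(2\pi)^m\|g\|_\infty$ for all $m$. So the elements of $\mathcal B$ are almost periodic, Lipschitz and real analytic.

Fix $a=b^{-s}\in A$, and take $\beta$ and $\psi$ from Lemma \ref{stairs}. By Jackson's theorem, $\psi=\sum_{j\ge0}\psi_j$, where $\psi_j$ is a real $1$-periodic trigonometric polynomial of degree at most $b^j$ and $\|\psi_j\|_\infty\le Cb^{-\beta j}$. Since $\beta>s$, the series
$$g_a(x)=\sum_{j=0}^\infty a^{-j}\psi_j(b^{-j}x)$$
converges in $\mathcal B$. Rearranging an absolutely convergent double series, we find that
$$W_ag_a=W_a\psi+\sum_{m=0}^\infty h_m,\qquad h_m(x)=\sum_{i=1}^\infty a^{-i}\psi_{m+i}(b^{-i}x).$$
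The frequencies of $h_m$ are at most $b^m$ in absolute value, and $\|h_m\|_\infty\le Cb^{-\beta m}$. By Bernstein's inequality, $\|h_m'\|_\infty\le Cb^{(1-\beta)m}$. Hence $W_ag_a-W_a\psi$ is $\beta$-H\"older.

It remains to combine the functions $g_a$ for $a\in A$. The operator $Rg(x)=g(x/b)$ maps $\mathcal B$ isometrically into itself, and
$$W_aR^jg-a^jW_ag=\sum_{n<j}a^nR^{j-n}g.$$
So if $q(z)=\sum q_jz^j$ has real coefficients with $\|q\|_1=\sum|q_j|<\infty$, and $g\in\mathcal B$, then
\begin{equation}\label{calculus}
W_a\,q(R)g-q(a)W_ag\in\mathcal B,\quad\text{with norm at most }\frac{\|q\|_1\|g\|_\infty}{1-a}.
\end{equation}
Let $c(z)=\sum c_jz^j$ be the power series in the statement of the theorem. For $a\in A$ put
$$q_a(z)=\frac{c(z)}{z-a}=\sum_jc_j\frac{z^j-a^j}{z-a}.$$
Then $\|q_a\|_1\le\|c\|_1/(1-a)$ and $q_a(a)\ne0$, and $q_a$ vanishes at all other points of $A$. The set $A$ is countable. Choose numbers $t_a>0$ with $\sum_{a\in A}t_a\|q_a\|_1\|g_a\|_\infty<\infty$, and define
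$$g=\sum_{a\in A}t_a\,q_a(R)g_a\in\mathcal B.$$
By \eqref{calculus}, for each $a\in A$ the function $f_a=W_ag$ differs from $t_aq_a(a)W_ag_a$ by an element of $\mathcal B$. So $f_a$ is a non-zero multiple of $W_a\psi+h$, where $\psi$ and $\beta$ are those chosen for $a$, and $h$ is $\beta$-H\"older. Lemma \ref{stairs} completes the proof.
\end{proof}

\end{document}
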